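\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{P}^1}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\oM}{\overline{\mathcal{M}}}
\newcommand{\Chiodo}{\mathsf{C}}
\newcommand{\sfK}{\mathsf{K}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\st}{\mathrm{st}}
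\newcommand{\Rpi}{R^\bullet\pi_*}
\numberwithin{equation}{section}

\begin{document}

\title{Divisible ramification and a cycle-valued $qr$-ELSV formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift Zvonkine's $qr$-ELSV formula from an equality of numbers to an equality in the Chow group, for every target curve and all ramification profiles: the virtual class of stable maps with $r$-divisible ramification is an explicit tautological multiple of the virtual class of all relative stable maps. This answers a question of Shadrin, Spitz, and Zvonkine. Taking the degree gives a geometric proof of the $qr$-ELSV formula.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Zvonkine's $qr$-ELSV formula, proved by Dunin-Barkowski, Kramer, Popolitov, and Shadrin in~\cite{DKPS}, equates a relative Gromov--Witten invariant of $\CP$ with an integral of a Chiodo class. In this paper we show that it is obtained by taking the degree of an identity between cycles on the space of relative stable maps. We prove that identity in all genera, for all target curves, and for all profiles. This introduction defines the objects involved, states the results, and reduces the main one to two independent statements.

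We work over $\C$, and Chow groups have rational coefficients. A line bundle and its first Chern class are denoted by the same letter.

\subsection{Zvonkine's \texorpdfstring{$qr$}{qr}-ELSV formula}

\subsubsection{Spin Hurwitz numbers}
Let $q,r\geq1$, and let $\mu=(\mu_1,\dots,\mu_n)$ be a partition of $d$ such that $d/q$ and $m=(2g-2+n+d/q)/r$ are integers. The connected $q$-orbifold $r$-spin Hurwitz number counts covers of $\CP$ with profiles $(q,\dots,q)$ and $\mu$ and with $m$ completed $(r+1)$-cycles. By~\cite{OP} it equals
\begin{equation}\label{eq:hurwitz}
h^{\circ,q,r}_{g;\mu}=\frac{(r!)^m}{m!\,(d/q)!}\int_{[\oM_{g,m}(\CP;(q,\dots,q),\mu)]^{\vir}}\prod_{i=1}^m\psi_i^r\,\ev_i^*[\mathrm{pt}],
\end{equation}
and we take this as its definition. Relative points are always labelled in this paper.

\subsubsection{Chiodo classes}
Let $\epsilon\colon\oM^{r,s}_{g;a_1,\dots,a_n}\to\oM_{g,n}$ be the moduli space of $r$th roots of $\omega_{\log}^{\otimes s}(-\sum a_ip_i)$, with universal curve $\pi$ and universal root $S$. The Chiodo class is
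\begin{equation}
\Chiodo_{g,n}(r,s;a_1,\dots,a_n)\coloneqq\epsilon_*c(-\Rpi S).
\end{equation}
We need one feature of Chiodo's formula~\cite{Chiodo} for $\mathrm{ch}_k(\Rpi S)$: the parameter $s$ enters it only through the term $B_{k+1}(s/r)\kappa_k/(k+1)!$, where $B_{k+1}$ is the Bernoulli polynomial.

Write $\mu_i=qr[\mu_i]+\langle\mu_i\rangle$ with $0\leq\langle\mu_i\rangle<qr$. The following formula was conjectured in~\cite{Zvonkine} for $q=1$ and in~\cite{KLPS} for all $q$.

\begin{theorem}[\cite{DKPS}]\label{thm:ELSV}
For $2g-2+n>0$,
\begin{equation}\label{eq:ELSV}
h^{\circ,q,r}_{g;\mu}=r^{2g-2+n}(qr)^m\prod_{i=1}^n\frac{\big(\frac{\mu_i}{qr}\big)^{[\mu_i]}}{[\mu_i]!}\int_{\oM_{g,n}}\frac{\Chiodo_{g,n}(qr,q;qr-\langle\mu_1\rangle,\dots,qr-\langle\mu_n\rangle)}{\prod_{i=1}^n(1-\frac{\mu_i}{qr}\psi_i)}.
\end{equation}
\end{theorem}

For $r=1$ this is the Johnson--Pandharipande--Tseng formula~\cite{JPT}, and from now on we assume $r\geq2$.

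The proof in~\cite{DKPS} goes through topological recursion. The recursion has since been established for large families of weighted Hurwitz numbers~\cite{BDKS}, and it has led to further ELSV-type formulas, for instance in~\cite{BDKLM,ABDKS}. These formulas are equalities of numbers. Shadrin, Spitz, and Zvonkine~\cite[section~1.2]{SSZ} suggested that a stronger statement lies behind~\eqref{eq:ELSV}. Maps whose differential has an $r$th root should carry a virtual class, and this class should arise from the usual one by multiplication with $r$th powers of $\psi$-classes.

Leigh constructed the moduli space in question~\cite{Leigh1}. For $\CP$ with one relative point he also constructed the virtual class, and recovered from it the right-hand side of~\eqref{eq:ELSV} for $q=1$~\cite{Leigh2}. To our knowledge, the comparison of the two virtual classes has remained open.

\subsection{Stable maps with divisible ramification}

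\subsubsection{The ramification section}
Let $X$ be a smooth connected projective curve, let $D\subset X$ be a finite, possibly empty, subset, and put $T=T_X(-D)$. Fix $d\geq1$ and a partition of $d$ for each point of $D$, with $n$ parts in total. Let $M$ be the corresponding space of connected genus $g$ relative stable maps~\cite{Li}. Its virtual dimension is
\begin{equation}
b=2g-2+n+d\deg T.
\end{equation}
Let $\pi\colon C\to M$ and $f\colon C\to X$ be the underlying family of $n$-pointed stable maps to $X$. Fix a point $y\in X\setminus D$ and put
\begin{equation}
K=\omega_{\log},\qquad L=K\otimes f^*T,\qquad t=L-K,\qquad A=f^*\cO(y).
\end{equation}
The bundle $L$ has degree $b$. Since $X$ is a curve, $t^2=tA=A^2=0$.

The logarithmic differential of the map to the expanded target is a section $\delta$ of $L$. It is non-zero at the markings and over the nodes of the expanded target. It vanishes identically on exactly those components which that map contracts. The passage to $C$ only contracts two-pointed rational curves on which $\delta$ has no zeros, so $\delta$ is well defined on $C$.

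We will repeatedly use the following consequence of Serre duality. Let $W$ be a nodal curve, $N$ a line bundle of multidegree zero on it, and $E$ a finite set of smooth points meeting every connected component. Then
\begin{equation}\label{eq:H1}
H^1(W,\omega_W(E)\otimes N)=0.
\end{equation}

\subsubsection{The virtual class}
Let $\epsilon\colon M^r\to M$ be the space of $r$th roots $S$ of $L$, taken on the twisted curve with stabilizer of order $r$ at every node. This map is flat, proper, and quasi-finite~\cite{ChiodoTwisted}. Let $\phi\colon M^{1/r}\to M^r$ parametrize sections $\sigma$ of $S$ with $\sigma^r=\delta$. It is finite, because $\sigma\mapsto\sigma^r$ is homogeneous and sends only zero to zero. Put $\iota=\epsilon\circ\phi$.

The deformations of $\sigma$ are governed by the complex
\begin{equation}\label{eq:obs}
\Rpi\big[S\xrightarrow{\,r\sigma^{r-1}\,}L\big],
\end{equation}
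with $S$ in degree zero. Its second cohomology is $H^1(W,L)$, where $W$ is the union of the components on which $\delta$ vanishes identically. This group is zero by~\eqref{eq:H1}. So $\phi$ has a perfect relative obstruction theory, and hence a virtual pull-back $\phi^!$~\cite{Manolache}.

\begin{definition}[cf.~\cite{Leigh1,Leigh2}]\label{def:vir}
The space $M^{1/r}$ is the \emph{space of stable maps with $r$-divisible ramification}. For $b=rm$, its virtual class is $[M^{1/r}]^{\vir}\coloneqq\phi^!\epsilon^*[M]^{\vir}\in\CH_m(M^{1/r})$.
\end{definition}

\begin{remark}\label{rem:local}
Away from the zeros of $\delta$, the pair $(S,\sigma)$ is canonically trivial and the complex $S\to L$ is acyclic. Twisting a node there only replaces the base by a flat proper cover of degree one. Hence $\iota_*[M^{1/r}]^{\vir}$ does not change if one inserts or contracts two-pointed rational components on which $\delta$ has no zeros. In particular one may use the uncontracted domain, as Leigh does.
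\end{remark}

\subsection{The cycle-valued formula}

\subsubsection{Arbitrary target curves}
For $\ell,a\geq0$ define
\begin{equation}\label{eq:PG}
P_\ell=\sum_{k\geq0}\frac{(-u)^k}{k!\,K^k}\prod_{i=1}^{\ell+rk}(t+iK),\qquad
G_a(z)=\sum_{\substack{k\geq0\\ a+k>0}}\frac{(-u)^k(a+rk-1)!}{k!}\,z^{a-1+(r-1)k},
\end{equation}
where $t$ and $K$ are treated as free variables, and put
\begin{equation}\label{eq:RQ}
R=-K\log P_0,\qquad
Q=-\frac{G_0(z)+G_0(z')+ru\sum_{a=1}^{r-1}G_a(z)G_{r-a}(z')}{z+z'}.
\end{equation}
As series in $u$, both $R$ and $Q$ have polynomial coefficients, see lemma~\ref{lem:series}. For example, for $r=2$ we have $R=u(t+K)(t+2K)\big(1-u(2t+5K)+\cdots\big)$ and $Q=u^2+\cdots$. For $r=3$ we have $R=u(t+K)(t+2K)(t+3K)+\cdots$ and $Q=-u+\cdots$.

Let $\cN$ parametrize nodes of $C$ with an ordering of the two branches, and let $\psi',\psi''$ be the cotangent classes of the branches. It comes with maps $i\colon\cN\to C$ and $j=\pi\circ i$. For a series $w$ of classes on $C$ that is divisible by $u$, put
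\begin{equation}\label{eq:Phi}
\Phi(w)\coloneqq\pi_*\Big(R\big|_{u=w}\Big)+\frac12\,j_*\Big(t\,Q\big|_{u=w,\,z=\psi',\,z'=\psi''}\Big),\qquad H\coloneqq\frac1r\,\pi_*(L\cdot A).
\end{equation}
These are operational classes, defined as usual by means of $\pi^*$ and of the Gysin map $j^!$ for the boundary of the stack of prestable curves. Our main result is the following.

\begin{theorem}\label{thm:main}
For every target $(X,D)$, every genus, and all profiles such that $b=rm$, we have in $\CH_m(M)$
\begin{equation}\label{eq:main}
\iota_*[M^{1/r}]^{\vir}=[u^m]\,e^{\Phi(u)}\cap[M]^{\vir}.
\end{equation}
More generally, for a formal variable $v$,
\begin{equation}\label{eq:mainv}
e^{vH}\cap\iota_*[M^{1/r}]^{\vir}=[u^m]\,e^{\Phi(u+uvA)}\cap[M]^{\vir}.
\end{equation}
Moreover, for arbitrary $b$ we have $[u^k]\,e^{\Phi(u)}\cap[M]^{\vir}=0$ whenever $rk>b$.
\end{theorem}

Equation~\eqref{eq:mainv} contains one identity in each dimension from $0$ to $m$. Since $A^2=tA=0$, the one in dimension zero, which is the coefficient of $v^m$, reads
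\begin{equation}\label{eq:dimzero}
H^m\cap\iota_*[M^{1/r}]^{\vir}=\big(r!\,\pi_*(AK^r)\big)^m\cap[M]^{\vir}.
\end{equation}
For $X=\CP$ with profiles $(q,\dots,q)$ and $\mu$, the degree of~\eqref{eq:dimzero} is the $qr$-ELSV formula. We verify this in section~\ref{sec:degree}.

\subsubsection{The projective line with two relative points}
In the setting of theorem~\ref{thm:ELSV} the bundle $T$ is trivial, and the result can be stated in terms of Chiodo classes. Define classes $\sfK_k\in\CH^{(r-1)k}(\oM_{g,n})$ by
\begin{equation}
\sum_{k\geq0}\sfK_ku^k=\exp\Big(\sum_{k\geq1}s_k\kappa_{(r-1)k}u^k\Big),\qquad
\exp\Big(-\sum_{k\geq1}s_ku^k\Big)=\sum_{k\geq0}\frac{(rk)!}{k!}(-u)^k.
\end{equation}
For $2g-2+n=rm$, let $\Chiodo^{(k)}$ be the codimension $k$ part of $\Chiodo_{g,n}(r,1;r,\dots,r)$, and put
\begin{equation}
\Xi_{g,n}\coloneqq\sum_{k=0}^{(r-1)m}r^{m+1-g+k}\,\lambda_{(r-1)m-k}\,\Chiodo^{(k)}.
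\end{equation}

\begin{theorem}\label{thm:P1}
Let $\mu,\nu$ be arbitrary partitions of $d$ with $n$ parts in total, and suppose that $2g-2+n=rm>0$. Let $M=\oM_g(\CP;\nu,\mu)$, and let $\st\colon M\to\oM_{g,n}$ be the stabilization map. Then
\begin{equation}\label{eq:P1}
\st^*\sfK_m\cap[M]^{\vir}=\iota_*[M^{1/r}]^{\vir}=\st^*\Xi_{g,n}\cap[M]^{\vir}.
\end{equation}
\end{theorem}

The standard formula for the forgetful maps $p\colon\oM_{g,n+l}\to\oM_{g,n}$ gives
\begin{equation}
\sfK_m=\sum_{l=1}^m\frac{(-1)^{m-l}}{l!}\sum_{\substack{k_1+\dots+k_l=m\\ k_i\geq1}}p_*\prod_{i=1}^l\frac{(rk_i)!}{k_i!}\,\psi_{n+i}^{(r-1)k_i+1}.
\end{equation}
The term $l=m$ is $\frac{(r!)^m}{m!}p_*\prod\psi_{n+i}^r$, as predicted in~\cite{SSZ}. The other terms are the corrections that the prediction requires. Pushing forward to $\oM_{g,n}$, we obtain relations on the double ramification cycle.

\begin{corollary}\label{cor:DR}
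Let $2g-2+n>0$. In $\CH^*(\oM_{g,n})$ we have
\begin{equation}
\DR_g(\nu,-\mu)\cdot\sfK_k=\begin{cases}\DR_g(\nu,-\mu)\cdot\Xi_{g,n}&\text{if } rk=2g-2+n,\\ 0&\text{if } rk>2g-2+n.\end{cases}
\end{equation}
\end{corollary}

\begin{remark}
The factor $\DR_g$ cannot be dropped: for $r=2$ we have $\sfK_2=2\kappa_1^2-10\kappa_2$ and $\int_{\oM_{1,3}}\psi_1\sfK_2=-\frac16$. Nor can the boundary term in~\eqref{eq:Phi}. Take $r=3$ and $M=\oM_1(\CP,1)=\CP\times\oM_{1,1}$, so that $b=2$ and $[u^1]\Phi(u)$ has to vanish. Indeed, $\pi_*(6K^3+11tK^2)$ has degree $\frac{11}{12}$, and $\frac12j_*t$ has degree $2(\frac12-\frac1{24})=\frac{11}{12}$.
\end{remark}

\subsection{Sections of line bundles}

\subsubsection{General setup}
The idea of the proof is to forget the map and to let the pair $(L,\delta)$ vary freely. Consider the stack of tuples $(C,p_1,\dots,p_n,A,L,\delta)$, where $C$ is a connected prestable curve of genus $g$, the line bundles $A$ and $L$ have degrees $d$ and $b$, and $\delta\in H^0(C,L)$. Put $N=L\otimes K^{-1}$. We impose three open conditions:
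\begin{itemize}
\item[(i)] $K\otimes A^3$ is ample;
\item[(ii)] $\delta$ does not vanish at the markings;
\item[(iii)] $A$ and $N$ have degree zero on each component on which $\delta$ vanishes identically.
\end{itemize}
The space $M$ maps to this stack. Let $B$ be an open substack of finite type containing its image.

For a given deformation of the curve, the deformations of $(L,\delta)$ are governed by the complex $\cO\xrightarrow{\delta}L$. The obstructions lie in $H^1(C,\operatorname{coker}\delta)$, which vanishes by~\eqref{eq:H1}. So $B$ is smooth over the stack of prestable curves. In particular $B$ is smooth, and so are the universal curve and the space of nodes over it, which we again denote by $C$ and $\cN$.

By (i), $B$ is a quotient stack. We use the intersection theory of~\cite{EG}, in which the operational Chow ring of a smooth quotient stack coincides with its Chow group. Formulas~\eqref{eq:Phi} define classes on $B$, with $t=c_1(N)$. For $b=rm$ the construction of definition~\ref{def:vir} also works over $B$. It gives a stack $B^{1/r}\to B$ and a class
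\begin{equation}\label{eq:zeta}
\zeta\coloneqq\iota_*\phi^!\epsilon^*\in\CH^{(r-1)m}(B)\qquad\text{with}\qquad\iota_*[M^{1/r}]^{\vir}=\zeta\cap[M]^{\vir}.
\end{equation}

\subsubsection{Isolated zeros}
Let $B^\circ\subset B$ be the open substack where the zeros of $\delta$ are isolated. In the fibre power $C^k$ over $B^\circ$, let $Z_k$ be the closure of the locus of distinct smooth points $x_1,\dots,x_k$ at which $\delta$ vanishes to order at least $r$. Put $w=ue^{vA}$, let $w_l$ be its pull-back from the $l$th factor, and define
\begin{equation}\label{eq:F}
F\coloneqq\sum_{k\geq0}\frac1{k!}\,(C^k\to B^\circ)_*\big(w_1\cdots w_k\cap[Z_k]\big)\in\CH^*(B^\circ)[[u,v]].
\end{equation}

\begin{proposition}\label{prop:isolated}
The following holds over $B^\circ$.
\begin{itemize}
\item[(a)] If $b=rm$, then $e^{vH}\zeta=[u^m]F$.
\item[(b)] We have $F\equiv e^{\Phi(w)}$ modulo the ideal $j_*(t^2\,\CH^*(\cN))$.
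\end{itemize}
\end{proposition}

\subsubsection{Non-isolated zeros}
Whole components of $M$ may map to the complement of $B^\circ$, and they do contribute to its virtual class. The key step of the proof is that, nevertheless, the action of a class on $[M]^{\vir}$ depends only on its restriction to $B^\circ$.

\begin{theorem}\label{thm:vanishing}
If $\alpha\in\CH^*(B)$ restricts to zero on $B^\circ$, then $\alpha\cap[M]^{\vir}=0$.
\end{theorem}

\begin{proof}[Proof of theorem~\ref{thm:main}]
By proposition~\ref{prop:isolated}, each coefficient of $e^{vH}\zeta-[u^m]e^{\Phi(w)}$ restricts on $B^\circ$ to a class of the form $j_*(t^2\beta)$. By excision, $\beta$ extends over $B$. So this coefficient is the sum of $j_*(t^2\beta)$ and a class that vanishes on $B^\circ$. The first summand annihilates $[M]^{\vir}$ because $t^2=0$ over $M$, and the second does so by theorem~\ref{thm:vanishing}. Over $M$ we have $w=u+uvA$, so~\eqref{eq:zeta} gives~\eqref{eq:mainv}, and hence~\eqref{eq:main}. If $rk>b$, then $Z_k$ is empty, and the same argument applies to $[u^k]e^{\Phi(u)}$.
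\end{proof}

We prove proposition~\ref{prop:isolated} in section~\ref{sec:isolated} and theorem~\ref{thm:vanishing} in section~\ref{sec:vanishing}. Section~\ref{sec:chiodo} deduces the statements on Chiodo classes.

\subsection{Further remarks}
The authors of~\cite{DKPS} expressed the hope for a geometric proof of theorem~\ref{thm:ELSV}. The proof obtained here uses neither topological recursion nor the infinite wedge. Its last step is the localization computation of~\cite{Leigh2}, extended to all $q$ by means of the orbifold target of~\cite{JPT}. In~\cite{Leigh2} Leigh announced a proof of~\eqref{eq:ELSV} for $q=1$ by degeneration; we are not aware that it has appeared.

Section~\ref{sec:isolated} follows the approach of Kazarian and Lando to isolated multisingularities~\cite{KL}. The recursion on the order of vanishing and its multiplicities at nodes are counterparts of~\cite[theorem~1]{KLZ}. See also~\cite{Rajan} for de Jonqui\`eres loci in families. A different cycle-valued refinement of the classical ELSV formula, which compares stable maps with admissible covers, is proved in~\cite{NSS}.

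Our results are not equivariant, since the relation $t^2=0$ is used in an essential way. In particular, we do not obtain a Gromov--Witten interpretation of the lower-degree terms of the integrand in~\eqref{eq:ELSV}.

\section{Multiple zeros of sections with isolated zeros}\label{sec:isolated}

Throughout this section we work over $B^\circ$.

\subsection{Local structure}
Here the pair $(L,\delta)$ is the same as a relative effective Cartier divisor. Its deformations near different points are independent and unobstructed. Near a smooth zero of order $\ell$, the section $\delta$ is a unit times a monic polynomial of degree $\ell$. Near a node $xy=s$ at which $\delta$ has orders $a,a'\geq1$ along the two branches, it is, for suitable coordinates $x$ and $y$, a unit times
\begin{equation}\label{eq:model}
x^a+y^{a'}+\sum_{0\leq p<a}c_px^p+\sum_{0<p<a'}c'_py^p.
\end{equation}
The non-leading coefficients of all these polynomials, together with the smoothing parameters of all nodes, form part of a coordinate system on a smooth chart of $B^\circ$. So a smooth zero of order $\ell$ occurs in codimension $\ell-1$. A zero at a node has length $a+a'$ and occurs in codimension $a+a'$.

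\begin{proof}[Proof of proposition~\ref{prop:isolated}(a)]
The locus where $\delta$ has exactly $l$ smooth zeros has codimension at least $b-l$. If $\delta=\sigma^r$, then every smooth zero has order divisible by $r$, so $l\leq m$. Equality holds only if $\operatorname{div}\delta=r\sum x_i$ for distinct smooth points $x_i$. As $B^{1/r}\to B$ is quasi-finite, $B^{1/r}$ has the expected dimension over $B^\circ$, and its generic points are of this form, with $C$ smooth. Near them it is the smooth stack of divisors $\sum x_i$, which embeds into $B^\circ$. Thus $\zeta$ is $1/m!$ times the push-forward of $[Z_m]$.

The divisor of $\delta$ is flat over $Z_m$, so on $Z_m\times_{B^\circ}C$ its cycle is $r$ times the sum of the graphs of the $x_i$. Hence $H\cap[Z_m]=\sum_ix_i^*A\cap[Z_m]$, and the claim follows.
\end{proof}

\subsection{The recursion}
We need two pointed versions of $F$. For $\ell\geq0$, let $Z_{\ell;k}\subset C\times_{B^\circ}C^k$ be the closure of the locus of distinct smooth points $x_0,\dots,x_k$ at which $\delta$ has orders at least $\ell,r,\dots,r$. For $a,a'\geq1$, and also for $a=a'=0$, define $Z_{a,a';k}\subset\cN\times_{B^\circ}C^k$ in the same way, with $x_0$ replaced by a node at which $\delta$ has orders at least $a$ and $a'$. Summing over $k$ as in~\eqref{eq:F}, we get series $F_\ell$ on $C$ and $F_{a,a'}$ on $\cN$. Clearly
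\begin{equation}\label{eq:initial}
F_0=\pi^*F,\qquad u\partial_uF=\pi_*(wF_r).
\end{equation}
Below, a sum over $a+a'=\ell$ always runs over $a,a'\geq1$.

\begin{proposition}\label{prop:recursion}
For $\ell\geq0$ and $a,a'\geq1$ we have
\begin{align}
(t+(\ell+1)K)F_\ell&=F_{\ell+1}+rwF_{\ell+r}+\frac12\sum_{a+a'=\ell}aa'\,i_*F_{a,a'},\label{eq:R1}\\
(t+a\psi')F_{a,a'}&=F_{a+1,a'}+rwF_{a+r,a'},\label{eq:R2}\\
tF_{0,0}&=F_{1,1}+rw(F_{r,1}+F_{1,r})+r^2w^2F_{r,r},\label{eq:R3}\\
j^*F&=F_{0,0}+rw\sum_{a+a'=r}F_{a,a'},\label{eq:R4}
\end{align}
as well as the analogue of~\eqref{eq:R2} for the second branch.
\end{proposition}

\begin{proof}
Each equation computes the divisor of a section on one of the closures above, so we first list their boundary divisors. Suppose that $p$ of the points, of total prescribed order $o$, come together. In the limit $\delta$ has a zero of length at least $o$ there. By the local structure, the dimension drops by at least $p-1$ if the limit is a smooth point. It drops by at least $p$ if the limit is a node other than the distinguished one. So, apart from degenerations at the distinguished node, there are two kinds of boundary divisors: two points meet at a smooth point, or one point reaches a node. At the generic point of such a divisor, the zeros at all the points have exactly the prescribed lengths.

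\emph{Equation~\eqref{eq:R1}.} Let $\partial$ be a local generator of $K^{-1}$. On $Z_{\ell;k}$ the lower derivatives of $\delta$ vanish at $x_0$, so $(\partial^\ell\delta)(x_0)$ defines a section of $L\otimes K^\ell$. On the open part it cuts out $Z_{\ell+1;k}$ with multiplicity one. Where $x_0$ meets $x_l$, the section $\delta$ is a unit times $(x-x_0)^\ell(x-x_l)^r$, so the multiplicity is $r$. These $k$ divisors give the term $rwF_{\ell+r}$. Boundary divisors not involving $x_0$ do not contribute.

Suppose that $x_0$ reaches a node with $a+a'=\ell$, and write $(x_0,y_0)$ for its coordinates, so that $s=x_0y_0$. Substituting $y=s/x$, we see that for $s\neq0$ the function~\eqref{eq:model} must equal $x^{-a'}(x-x_0)^\ell$. Comparing coefficients gives
\begin{equation}\label{eq:cusp}
y_0^{a'}=(-1)^\ell x_0^a,
\end{equation}
and shows that $c_p$ and $c'_p$ are constant multiples of $x_0^{a-p}$ and $y_0^{a'-p}$. So $Z_{\ell;k}$ is locally the product of the plane curve~\eqref{eq:cusp} and a smooth space. With $\partial=x\partial_x$, our section is a unit times $x_0^a$, which vanishes to order $aa'$ on this curve. The factor $\frac12$ accounts for the ordering of the branches.

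\emph{Equation~\eqref{eq:R4}.} The map $j$ is locally the inclusion of a divisor $s=0$. On the open part of $Z_k$, the function $s$ cuts out $Z_{0,0;k}$ with multiplicity one. Where a point reaches the node, $s$ is the product of the coordinates on the curve~\eqref{eq:cusp} with $\ell=r$. It vanishes there to order $a+a'=r$.

\emph{Equation~\eqref{eq:R2}.} Over $\cN$ we have $K=0$ and $L=t$. The coefficient of $x^a$ on the first branch is a section, on $Z_{a,a';k}$, of a line bundle with class $t+a\psi'$. On the open part it cuts out $Z_{a+1,a';k}$ with multiplicity one. If $p$ points reach the distinguished node along the first branch and $p'$ along the second, the orders become at least $a+rp$ and $a'+rp'$, so the dimension drops by at least $p+p'$. The section is generically non-zero on the divisors with $(p,p')=(0,1)$. For $(p,p')=(1,0)$, the restriction of $\delta$ to the first branch is a unit times $x^a(x-x_l)^r$, so the multiplicity is $r$.

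\emph{Equation~\eqref{eq:R3}.} Consider the value of $\delta$ at the node, as a section on $Z_{0,0;k}$. With $p,p'$ as above, wherever this section vanishes the orders are at least $o=\max(rp,1)$ and $o'=\max(rp',1)$. The dimension then drops by at least
\begin{equation}
o+o'-1-(r-1)(p+p')=\max(p,1)+\max(p',1)-1.
\end{equation}
So the divisors have $p,p'\in\{0,1\}$. Fix which points arrive along which branch. Then the restrictions of~\eqref{eq:model} to the two branches are $(x-\xi)^o$ and $(y-\xi')^{o'}$, subject only to the equality $(-\xi)^o=(-\xi')^{o'}$ of their constant terms. On this plane curve the constant term vanishes to order $oo'$. The four values of $(p,p')$ give the four terms of~\eqref{eq:R3}.
\end{proof}

\subsection{Solution of the recursion}
For a sequence $(x_\ell)$ put $(\mathcal{D}x)_\ell=x_{\ell+1}+ru\,x_{\ell+r}$. Write $G_a=G_a(z)$ and $G'_a=G_a(z')$. Comparing coefficients in~\eqref{eq:PG}, we find
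\begin{gather}
(\mathcal{D}P)_\ell=(t+(\ell+1)K)P_\ell,\qquad -K\partial_uP_0=P_r,\label{eq:Pid}\\
(\mathcal{D}G)_0=1,\qquad(\mathcal{D}G)_a=azG_a\quad(a\geq1),\qquad -z\partial_uG_a=G_{a+r}\quad(a\geq0).\label{eq:Gid}
\end{gather}
Define series $\rho_\ell$ and $\eta_\ell$ by $\rho_0=1$, $\eta_0=0$, and
\begin{equation}\label{eq:rhoeta}
(\mathcal{D}\rho)_\ell=(t+(\ell+1)K)\rho_\ell,\qquad(\mathcal{D}\eta)_\ell=-\sum_{a+a'=\ell}aa'G_aG'_{a'}\qquad(\ell\geq0).
\end{equation}
By induction on the power of $u$ and then on $\ell$, these equations have a unique solution, and its coefficients are polynomials.

\begin{lemma}\label{lem:series}
We have $\rho_r=\partial_uR$ and $\eta_r=\partial_uQ$. In particular, $R$ and $Q$ have polynomial coefficients.
\end{lemma}

\begin{proof}
By~\eqref{eq:Pid}, $\rho_\ell=P_\ell/P_0$, which gives the first claim. For the second, put for $\ell\geq1$
\begin{equation}
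\alpha_\ell=\sum_{a+a'=\ell}a'G_aG'_{a'},\qquad\beta_\ell=G'_\ell+ru\sum_{a=1}^{r-1}G_aG'_{\ell+r-a}.
\end{equation}
Using~\eqref{eq:Gid} we compute
\begin{align*}
(\mathcal{D}\alpha)_\ell&=\sum_{a+a'=\ell}a'(\mathcal{D}G)_aG'_{a'}+\ell\,(\mathcal{D}G)_0G'_\ell+ru\sum_{a=1}^{r-1}(\ell+r-a)G_aG'_{\ell+r-a}\\
&=z\sum_{a+a'=\ell}aa'G_aG'_{a'}+\frac1{z'}(\mathcal{D}\beta)_\ell.
\end{align*}
The equations for $\eta$ with $\ell\geq1$ determine all $\eta_\ell$ with $\ell\geq2$. Since $r\geq2$, we get
\begin{equation}
-z\eta_r=\alpha_r-\frac{\beta_r}{z'}=\sum_{a+a'=r}a'G_aG'_{a'}+\partial_uG'_0+ru\sum_{a+a'=r}G_a\,\partial_uG'_{a'}.
\end{equation}
The series $\eta_r$ is symmetric in $z$ and $z'$. Adding the equation with $z$ and $z'$ exchanged, we obtain
\begin{equation}
-(z+z')\eta_r=\partial_u\Big(G_0+G'_0+ru\sum_{a+a'=r}G_aG'_{a'}\Big).
\end{equation}
The last claim follows because $R$ and $Q$ vanish at $u=0$.
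\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:isolated}(b)]
In the series $G$, $\rho$, and $\eta$ we substitute $w,\psi',\psi''$ for $u,z,z'$.

By induction on the power of $u$ and then on $a+a'$, equations~\eqref{eq:R2} and~\eqref{eq:R3} express each $F_{a,a'}$ with $a,a'\geq1$ as a multiple of $tF_{0,0}$. So these series are divisible by $t$, and~\eqref{eq:R4} gives $tF_{0,0}\equiv t\,j^*F$ modulo $t^2$. By~\eqref{eq:Gid}, the series $t\,G_aG'_{a'}\,j^*F$ satisfy the same equations modulo $t^2$. Hence
\begin{equation}
F_{a,a'}\equiv t\,G_aG'_{a'}\,j^*F\pmod{t^2}.
\end{equation}

Next we work modulo the ideal $i_*(t^2\,\CH^*(\cN))$ on $C$. As $i^*K=0$, multiplication by $t+(\ell+1)K$ then annihilates every class $i_*(t\beta)$. Equation~\eqref{eq:R1} determines all $F_\ell$ from $F_0=\pi^*F$, and comparison with~\eqref{eq:rhoeta} gives
\begin{equation}
F_\ell\equiv\Big(\rho_\ell+\frac12\,i_*(t\eta_\ell)\Big)\,\pi^*F.
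\end{equation}
By~\eqref{eq:initial} and lemma~\ref{lem:series}, it follows that $u\partial_uF\equiv F\cdot u\partial_u\Phi(w)$ modulo $j_*(t^2\,\CH^*(\cN))$. Since $F=1$ at $u=0$, this proves the claim.
\end{proof}

\section{Proof of the vanishing theorem via Mumford's relation}\label{sec:vanishing}

A contracted subcurve contributes the dual of its Hodge bundle to the obstruction theory of $M$. A class supported where $\delta$ vanishes on that subcurve contributes, roughly, its bundle of logarithmic differentials. We show that the product of the two contributions is divisible by $t^2$. Some care is needed, because the residue theorem on neighbouring contracted subcurves makes the vanishing conditions on $\delta$ dependent.

\subsection{Reduction to one subcurve}
Let $B'$ be a connected component of the stack parametrizing an object of $B$, a connected proper subcurve $C_0$ without markings, and an ordering of the $k$ nodes that join $C_0$ to the rest of $C$. The map $\xi\colon B'\to B$ is finite, and it is pulled back from a gluing map of prestable curves. As $B$ is smooth over the stack of curves, $B'$ is smooth. Let $Y\subset B'$ be the closed locus where $\delta|_{C_0}=0$.

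Finitely many such loci $Y$ cover $B\setminus B^\circ$. By excision, a class $\alpha$ as in theorem~\ref{thm:vanishing} is therefore a sum of classes $\xi_*\alpha'$, where $\alpha'\in\CH^*(B')$ is pushed forward from $Y$. By the projection formula, it is enough to prove that
\begin{equation}\label{eq:goal}
\alpha'\cap\xi^![M]^{\vir}=0\quad\text{on}\quad M'=M\times_BB'.
\end{equation}

Let $C_1,\dots,C_p$ be the connected components of the closure of $C\setminus C_0$. Denote by $g_l$ the arithmetic genus of $C_l$ and by $\E_l$ its Hodge bundle. For $l\geq1$, let $k_l$ be the number of points of $C_0\cap C_l$.

For each $l\geq0$, the closed locus in $M'$ where $\delta|_{C_l}=0$ is also open. Indeed, at a point of it the curve $C_l$ is contracted to a smooth point of the expanded target. The nearby curves map to an affine neighbourhood of this point, so they are contracted too.

The class $\alpha'$ acts as zero where $\delta|_{C_0}\neq0$. The rest of $M'$ is a disjoint union of open and closed substacks $M_J$, indexed by the subsets $J\subsetneq\{1,\dots,p\}$. On $M_J$ the section $\delta$ vanishes identically on $C_0$, and on $C_l$ exactly for $l\in J$. Fix $J$ with $M_J\neq\emptyset$, and put
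\begin{equation}
W=C_0\cup\bigcup_{l\in J}C_l.
\end{equation}
This curve has no markings, and over $M_J$ it is contracted. Its image defines a map $M_J\to X$. We write $T$ for the pull-back of $T$ under this map, and $t$ for its first Chern class.

\subsection{Classes supported on \texorpdfstring{$Y$}{Y}}

\begin{proposition}\label{prop:ideal}
The pull-back of $\alpha'$ to $M_J$ lies in the ideal of the operational Chow ring generated by the classes
\begin{equation}\label{eq:generators}
t^{k-1-|I|}\,e(\E_0\otimes T)\prod_{l\in I}e(\E_l^\vee),\qquad I\subset J.
\end{equation}
\end{proposition}

\begin{proof}
Let $U\subset B'$ be the open substack where $N$ has multidegree zero on $W$ and where $\delta|_{C_l}\neq0$ for all $l\in\{1,\dots,p\}\setminus J$. By~\eqref{eq:H1}, the spaces
\begin{equation}
V_W=H^0(W,L),\qquad V=H^0(C_0,L)
\end{equation}
form vector bundles on $U$. For $I\subset J$, let $U_I\subset U$ be the closed substack where $\delta|_W=0$ and $N|_{C_l}$ is trivial for all $l\in I$. The space $M_J$ maps to the smallest of these, $U_J$.

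\emph{Step 1: the substacks $U_I$ are smooth.} We claim that restricting $(L,\delta)$ to $W$, while keeping the curve, defines a smooth morphism from $U$. Let $C'$ be the closure of $C\setminus W$, and let $E=W\cap C'$. The relative deformations are governed by the complex $\cO_{C'}(-E)\to L|_{C'}(-E)$. So the obstructions lie in
\begin{equation}
H^1(W',L(-E))=H^1(W',\omega_{W'}(E')\otimes N),
\end{equation}
where $W'\subset C'$ is the union of the components on which $\delta$ vanishes identically, and $E'$ consists of the nodes joining $W'$ to the rest of $C'$. By the definition of $U$, the set $E'$ meets every connected component of $W'$. The claim now follows from~\eqref{eq:H1}.

The target of this morphism is the total space of $V_W$ over the Picard stack of $W$. That Picard stack is smooth over the product of the generalized Jacobians of the $C_l$, $l\in J$. Hence $U_\emptyset\subset U$ is smooth with normal bundle $V_W$, and $U_I\subset U_\emptyset$ is smooth with normal bundle $\bigoplus_{l\in I}\E_l^\vee$.

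\emph{Step 2: specialization to the normal cone.} Let $\Gamma$ be the kernel of the restriction map $V_W\to V$, viewed as a closed cone in $V_W$. Over $Y\cap U$, the section $\delta|_W$ and all its multiples lie in $\Gamma$. So the normal cone of $U_\emptyset$ in $Y\cap U$ lies in $\Gamma$ as well. Therefore the restriction of $\alpha'$ to $U_\emptyset$ is the intersection of the zero section of $V_W$ with a class pushed forward from $\Gamma|_{U_\emptyset}$.

\emph{Step 3: the Chow group of $\Gamma|_{U_\emptyset}$.} There is an exact sequence
\begin{equation}\label{eq:residues}
V_W\to V\to\bigoplus_{l\in J}H^1(C_l,\omega_{C_l}\otimes N)\to0.
\end{equation}
The $l$th summand is a line if $N|_{C_l}$ is trivial, and it is zero otherwise. Over $U_I$, let $V_I\subset V$ be the kernel of the map to the summands with $l\in I$. It is a subbundle containing the image of $V_W$. Over the stratum $U_I^\circ=U_I\setminus\bigcup_{I'\supsetneq I}U_{I'}$ it equals this image.

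Thus $\Gamma$ is a vector bundle over $U_I^\circ$, and every class on it is pulled back from a class $\alpha_I$ on $U_I^\circ$. Extend $\alpha_I$ to $U_I$, pull it back to $V_W|_{U_I}$, and apply the localized Euler class of the section of $V_I$ given by the map $V_W\to V_I$. The result is a class on $\Gamma|_{U_I}$ that extends the given one. By excision and induction on $|I|$, classes of this kind generate $\CH_*(\Gamma|_{U_\emptyset})$. The intersection of such a class with the zero section of $V_W$ is $e(V_I)\alpha_I$.

So $\alpha'|_{U_\emptyset}$ is a sum of push-forwards of classes $e(V_I)\alpha_I$ from the substacks $U_I$. By step~1 and the self-intersection formula,
\begin{equation}
\alpha'|_{U_J}=\sum_{I\subset J}\alpha_I|_{U_J}\cdot e(V_I)\prod_{l\in I}e(\E_l^\vee).
\end{equation}

\emph{Step 4: restriction to $M_J$.} Here $V=H^0(C_0,K)\otimes T$, and the map to the $l$th summand in~\eqref{eq:residues} is the sum of the residues at the points of $C_0\cap C_l$. The residues at the $k$ nodes satisfy one relation, namely that their total is zero. As $I\neq\{1,\dots,p\}$, the conditions defining $V_I$ are independent of each other and of this relation. So $V_I$ is an extension of $T^{\oplus(k-1-|I|)}$ by $\E_0\otimes T$, which gives~\eqref{eq:generators}.
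\end{proof}

\subsection{The contribution of the virtual class}

\begin{proof}[Proof of theorem~\ref{thm:vanishing}]
Since $W$ is contracted, there is a class $\beta\in\CH_*(M_J)$ such that
\begin{equation}\label{eq:split}
\xi^![M]^{\vir}\big|_{M_J}=e\big(H^1(W,\cO)\otimes T\big)\cap\beta.
\end{equation}
For $D=\emptyset$ this follows from the splitting axiom and the formula for constant maps~\cite{Behrend}. The reason is the same in general. The class $[M]^{\vir}$ is a virtual pull-back for the relative obstruction theory given by $\Rpi f^*T$~\cite[section~2.2]{AMW}. Over $M_J$ the obstruction space surjects onto $H^1(W,f^*T)$. The obstruction cone lies in the kernel, because constant maps from $W$ to the smooth locus of the expanded target are unobstructed.

The bundle $H^1(W,\cO)$ has a filtration whose quotients are $\E_0^\vee$ and, for each $l\in J$, the bundle $\E_l^\vee$ and a trivial bundle of rank $k_l-1$. So the product of~\eqref{eq:generators} with the Euler class in~\eqref{eq:split} is divisible by
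\begin{equation}
t^{k-1-|I|}\cdot e(\E_0\otimes T)\,e(\E_0^\vee\otimes T)\cdot\prod_{l\in I}t^{k_l-1}e(\E_l^\vee)\,e(\E_l^\vee\otimes T).
\end{equation}
Mumford's relation $c(\E)c(\E^\vee)=1$~\cite{Mumford} shows that the middle factor is $t^{2g_0}$. Each factor of the last product is divisible by $t$. This is clear if $k_l\geq2$. If $k_l=1$, then $g_l\geq1$ by stability, and the term free of $t$ is $\lambda_{g_l}^2=0$.

The whole expression is thus divisible by $t^{2g_0+k-1}$. The contracted curve $C_0$ is stable, so $2g_0+k-1\geq2$. Since $t^2=0$, equation~\eqref{eq:goal} follows from proposition~\ref{prop:ideal}.
\end{proof}

\section{Chiodo classes and the \texorpdfstring{$qr$}{qr}-ELSV formula}\label{sec:chiodo}

In this section $X=\CP$ and $D=\{0,\infty\}$. Then $L=K$, $t=0$, and $\delta=df/f$.

\subsection{The identity of cycles}

\begin{proof}[Proof of theorem~\ref{thm:P1}]
Every component of $C$ not contracted by $f$ has special points over $0$ and over $\infty$. So stabilizing $C$ contracts only two-pointed rational curves, and $\delta$ has no zeros on them. In particular $\pi_*K^{k+1}=\st^*\kappa_k$. At $t=0$ we have $R=\sum_ks_ku^kK^{(r-1)k+1}$, so
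\begin{equation}\label{eq:PhiK}
e^{\Phi(u)}=\sum_{k\geq0}u^k\,\st^*\sfK_k.
\end{equation}
The first equality in~\eqref{eq:P1} is therefore~\eqref{eq:main}.

For the second we may work with the stabilized curve, by remark~\ref{rem:local}. The section $\delta$ defines a map from $M$ to the total space of the bundle $V=\pi_*K$ over $\oM_{g,n}$. This bundle has rank $g-1+n$ and Chern classes $\lambda_i$. Let $\epsilon\colon\mathcal{S}\to\oM_{g,n}$ be the space of $r$th roots $S$ of $K$. Let $\Sigma\to\mathcal{S}$ be the cone of their sections, and let $\phi\colon\Sigma\to\epsilon^*V$ be the $r$th power map. Since $R^1\pi_*K=0$, the obstruction theory~\eqref{eq:obs} is perfect on all of $\Sigma$. So
\begin{equation}
\iota_*[M^{1/r}]^{\vir}=\st^*\epsilon_*\theta\cap[M]^{\vir},\qquad\text{where}\quad\theta=\phi_*\phi^![\epsilon^*V]\in\CH^*(\epsilon^*V)=\CH^*(\mathcal{S}).
\end{equation}

Represent $\Rpi S$ by a complex of vector bundles $E_0\to E_1$. Then $\Sigma$ is the zero locus of a section of $E_1$ over $E_0$. By the functoriality of virtual pull-backs, $\phi^![\epsilon^*V]$ is the localized Euler class of this section.

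Let a torus scale $S$ with weight $\tau/r$ and $V$ with weight $\tau$. Then $\theta$ lifts to a class $\theta_\tau\in\CH^*(\mathcal{S})[\tau]$. The tautological section of $E_0$ over $\Sigma$ vanishes along the zero section. Hence $e(E_0)\cap\phi^![\epsilon^*V]$ is the push-forward of $e(E_1)$ from the zero section, where the Euler classes are equivariant. Applying $\phi_*$ gives $e(E_0)\theta_\tau=e(E_1)e(V)$. The rank of $\Rpi S$ is $m+1-g$, so
\begin{equation}
\theta_\tau=\sum_{i,k\geq0}\lambda_i\,\tau^{g-1+n-i}\,c_k(-\Rpi S)\,(\tau/r)^{g-1-m-k}.
\end{equation}
The class $\theta$ is the coefficient of $\tau^0$, that is, the sum of the terms with $i+k=(r-1)m$. Replacing $S$ by $S(-\sum p_i)$ does not change the Chern classes, because the line bundles $S|_{p_i}$ are torsion. Hence $\epsilon_*\theta=\Xi_{g,n}$.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:DR}]
By the rigidification lemma of~\cite{MP}, the virtual class of rubber maps with one extra marking is the push-forward of the virtual class of rigid maps with that marking sent to $y$. Together with the dilaton equation, this gives
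\begin{equation}
\st_*\big(\pi_*(AK)\cap[M]^{\vir}\big)=(2g-2+n)\,\DR_g(\nu,-\mu).
\end{equation}
Now apply theorem~\ref{thm:P1} in the first case, and~\eqref{eq:PhiK} with the last claim of theorem~\ref{thm:main} in the second.
\end{proof}

\subsection{Taking the degree}\label{sec:degree}
We return to the notation of theorem~\ref{thm:ELSV}, so that $\nu=(q,\dots,q)$ and $n$ is the length of $\mu$.

\begin{proof}[Proof that equation~\eqref{eq:dimzero} gives theorem~\ref{thm:ELSV}]
To find the degree of the right-hand side of~\eqref{eq:dimzero}, represent the $m$ copies of $A$ by different fibres of $f$. The $m$ points then cannot collide, and $K$ agrees with the $\psi$-class at each of them. By~\eqref{eq:hurwitz}, the degree is $m!\,(d/q)!\,h$, where $h=h^{\circ,q,r}_{g;\mu}$.

For the left-hand side we use the branch morphism $M\to\mathrm{Sym}^{rm}\CP$ of~\cite{FP}. The pull-back of the hyperplane bundle is the determinant of $\Rpi\big((L-\cO)\otimes(\cO-A^{-1})\big)$. By Grothendieck--Riemann--Roch, its class is $\pi_*(L\cdot A)=rH$. On $M^{1/r}$ the branch divisor is $r$ times a divisor of degree $m$~\cite{Leigh1}. This gives a map $\mathrm{br}\colon M^{1/r}\to\mathrm{Sym}^m\CP$, under which the hyperplane class pulls back to $H$. So~\eqref{eq:dimzero} says that $\mathrm{br}$ has virtual degree $m!\,(d/q)!\,h$.

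Let $\mathcal{X}$ be $\CP$ with an orbifold point of order $q$ at $0$, and now put $T=T_{\mathcal{X}}(-\infty)$. Consider twisted stable maps to $\mathcal{X}$ with $f^*\infty=\sum\mu_ip_i$ and no other markings. Apply definition~\ref{def:vir} to them, with $L=K\otimes f^*T$, on twisted curves whose stabilizers act faithfully on $S$. Call the resulting space $M_q^{1/r}$. Its branch map to $\mathrm{Sym}^m\C$ is proper. Over $\mathrm{Sym}^m\C^*$ it is the quotient of $M^{1/r}$ by the relabellings of the zeros of $f$, with the same obstruction theory. Hence
\begin{equation}
\mathrm{br}_*[M_q^{1/r}]^{\vir}=m!\,h\,[\mathrm{Sym}^m\C].
\end{equation}

Let a torus act on $\CP$ with tangent weight $\tau$ at $0$. The only fixed point of $\mathrm{Sym}^m\C$ has tangent weights $\tau,2\tau,\dots,m\tau$. So virtual localization~\cite{GP} gives
\begin{equation}\label{eq:loc}
h=\tau^m\int_{[\mathrm{Fix}]^{\vir}}\frac1{e(N^{\vir})}.
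\end{equation}

A fixed map consists of a genus $g$ curve $C_0$ contracted to $0$ and of $n$ rational curves $C_i$ attached to it, where $C_i$ is a Galois cover of degree $\mu_i$. On $C_i$ the pair $(S,\sigma)$ is unique, and $S$ has degree $\mu_i/qr$. On $C_0$ we have $S^{qr}\cong K^q$, and $S$ determines the map, as $f^*T=S^r\otimes K^{-1}$. The sections of $S|_{C_0}$ that vanish at the $n$ nodes form a root $S_0$ of $K^q(-\sum a_ip_i)$ with $a_i=qr-\langle\mu_i\rangle$.

Let $o_i$ be the order of the stabilizer of the $i$th node. There are $qr/o_i$ ways to glue $C_i$ to $C_0$, and $C_i$ has $\mu_i$ automorphisms. So the map $\mathrm{Fix}\to\oM^{qr,q}_{g;a_1,\dots,a_n}$ has degree $\prod_iqr/(o_i\mu_i)$.

The virtual tangent space is the tangent complex of the stack of twisted curves plus $\Rpi f^*T-\Rpi L+\Rpi S$. We split each of the last three terms into the cohomology of the $C_i$ and the cohomology of $C_0$ with vanishing at the nodes. The contributions to $1/e(N^{\vir})$ are as follows.
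\begin{itemize}
\item[(i)] Smoothing the $i$th node gives $o_i/(\tau/\mu_i-\psi_i)$.
\item[(ii)] On $C_i$ the bundle $K$ is equivariantly trivial, so $f^*T$ and $L$ cancel. On $C_0$ their difference has rank $-(2g-2+n)$ and weight $\tau/q$. Its Chern characters of positive degree vanish by Chiodo's formula for $q$th roots with $s=0$ and $s=q$, since $B_{k+1}(0)=B_{k+1}(1)$ for $k\geq1$. This gives $(\tau/q)^{2g-2+n}$.
\item[(iii)] The space $H^0(C_i,S)$ has weights $k\tau/\mu_i$ with $0\leq k\leq[\mu_i]$. Its moving part gives $(\mu_i/\tau)^{[\mu_i]}/[\mu_i]!$.
\item[(iv)] On $C_0$ the bundle $S$ has weight $\tau/qr$. At $\tau=qr$ it gives $c(-\Rpi S_0)$.
\end{itemize}
The first cohomology groups have no part of weight zero, and the weight zero part of $H^0(C_i,S)$ maps isomorphically to that of $H^0(C_i,L)$. So the fixed locus is unobstructed, and its virtual class is its fundamental class.

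Now set $\tau=qr$ in~\eqref{eq:loc}. The degree of the fixed locus and (i) combine to $\prod_i(1-\frac{\mu_i}{qr}\psi_i)^{-1}$. Together with $\tau^m$ and (ii)--(iv), this is equation~\eqref{eq:ELSV}.
\end{proof}

\end{document}
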